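\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\C}{\mathcal{C}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\mult}{mult}

\title[Inverted ellipsoids and concurrent normals]{Inverted ellipsoids and the concurrent normals conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the concurrent normals conjecture, which predicts that every convex body in $\R^n$ contains a point lying on $2n$ of its normals, fails in every dimension $n\geq 30$. The counterexamples are analytic and have positive curvature. They are obtained by superposing two inverted ellipsoids and passing to a distant parallel hypersurface. Iterating the construction gives convex hypersurfaces, of any finite order of smoothness, with only $O(n^{\log 2/\log 3})$ normals through each point of $\R^n$.
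\end{abstract}

\maketitle

\section{Introduction}

The concurrent normals conjecture \cite[Problem A3]{CFG}, an old problem of convex geometry, states that every convex body in $\R^n$ has an interior point which lies on the normals through at least $2n$ distinct points of its boundary. The center of an ellipsoid with unequal axes is the model case. The conjecture has been confirmed in low dimensions by Morse theory. We show that it is false in high dimensions. For a closed convex $\C^1$ hypersurface $M\subset\R^n$, set
$$
\nu(M):=\sup_{q\in\R^n}\#\{\,P\in M\mid \text{the normal line of $M$ at $P$ contains $q$}\,\}.
$$
The conjecture implies that $\nu(M)\geq 2n$ for every $M$.

\begin{thm}\label{thm:1}
For every $n\geq 30$ there exists a closed convex analytic hypersurface $M\subset\R^n$, with positive curvature, such that
$$
\nu(M)\leq 2\left\lceil \frac{2n}{3}\right\rceil+18<2n.
$$
In particular, the concurrent normals conjecture fails in these dimensions.
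\end{thm}

So the conjecture is not saved by assuming regularity, or by allowing the point of concurrence to lie outside the body. One might still hope for a lower bound which is linear in $n$. The next result rules this out.

\begin{thm}\label{thm:2}
For all integers $n,k\geq 2$ there exists a closed convex $\C^k$ hypersurface $M\subset\R^n$, with positive curvature, such that
$$
\nu(M)\leq 200\,n^{\log 2/\log 3}.
$$
\end{thm}

In both theorems $M$ may be taken as close to a round sphere as we please. The construction uses the first of two operations by which Ghomi and Howard \cite{GH} reformulated Carath\'eodory's conjecture: move a convex surface parallel to itself until it is nearly round, and blow up a neighborhood of one of its points by a M\"obius inversion. Both operations preserve umbilics, which was their concern. Only the first preserves concurrence of normals, although two terms of our support function can be interpreted through inversions with different centers (Note \ref{note:inversion}). We obtain a hypersurface with three rotational symmetries, each of which sends a whole cone of normals through certain points, such that no point receives all three cones (Section \ref{sec:basic}). Breaking the symmetries by quadratic forms yields Theorem \ref{thm:1} (Section \ref{sec:1}). Breaking them by lower dimensional copies of the construction yields Theorem \ref{thm:2} (Section \ref{sec:2}). We close with an explicit example (Section \ref{sec:ex}).

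The conjecture is elementary for $n=2$. For centrally symmetric bodies it follows from Lusternik--Schnirelmann theory, as in Kuiper's work on double normals \cite{kuiper}. Heil \cite{heil1,heil2} proved it for $n=3$, and Pardon \cite{pardon} proved it for $n=4$ when the boundary is $\C^{1,1}$. Martinez-Maure \cite{MM} studied it by means of support functions and hedgehogs, and Grebennikov and Panina \cite{GP} found points of six normals on almost every normal line. See Nasonov, Panina and Siersma \cite{NPS} for polytopes. Zamfirescu \cite{zamfirescu} showed that for most convex bodies, in the sense of Baire category, most points lie on infinitely many normals. As far as we know, the conjecture had not been decided in any dimension $n\geq 5$. Our results leave the dimensions $5\leq n\leq 29$ open.

\section{Parallel Hypersurfaces and Inverted Ellipsoids:\\ The Basic Construction}\label{sec:basic}

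We first reduce the problem to one about functions on the sphere. This reduction is standard; compare \cite[Note 2.5]{GH} and \cite{MM}. Throughout, $D$ denotes differentiation in Euclidean space, $\nabla$ is the gradient on a unit sphere, and $q^\top:=q-\langle q,X\rangle X$ is the component of a vector $q$ tangent to that sphere at the point $X$ under consideration.

\begin{lem}\label{lem:parallel}
Let $f\colon\S^{n-1}\to\R$ be $\C^{k+1}$, $k\geq 2$, or analytic. For large $R$, the map
$$
X\longmapsto \big(R+f(X)\big)X+\nabla f(X)
$$
parametrizes a closed convex hypersurface $M^R$ with positive curvature, which is $\C^k$ or analytic respectively. The normal line at the image of $X$ contains $q$ if and only if $\nabla f(X)=q^\top$, i.e., $X$ is a critical point of $f-\langle q,\cdot\rangle$.
\end{lem}

\begin{proof}
The differential of the map is the endomorphism $(R+f)I+\nabla^2f$ of $X^\perp$, which is positive definite for large $R$. So $R+f$ is the support function of a convex body with positive curvature, and our map is the inverse of its Gauss map \cite[Section 2.5]{schneider}. The normal line in question is therefore $\nabla f(X)+\R X$.
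\end{proof}

The hypersurfaces $M^R$ are mutually parallel, and $M^R/R$ converges to $\S^{n-1}$ in the $\C^k$ topology. Thus we need a function $f$ all of whose linear perturbations have few critical points. Write $n=2+m_0+m_1+m_2$, and accordingly
$$
X=(x,y_0,y_1,y_2),\qquad q=(p,s_0,s_1,s_2),
$$
where $x,p\in\R^2$ and $y_j,s_j\in\R^{m_j}$. Fix the constants
$$
c:=1.02,\qquad \delta:=0.0403,\qquad \eta:=c^2-1-\delta=0.0001,
$$
and set
$$
\ell_i:=c-x_i,\qquad \alpha_0:=0,\qquad \alpha_1:=-\frac1{\ell_1},\qquad \alpha_2:=\frac1{\ell_2}.
$$
On the disk $|x|\leq1$ we have $\ell_i\geq 0.02$ and $\alpha_1<\alpha_0<\alpha_2$. Our functions will be the restrictions to $\S^{n-1}$ of
\begin{equation}\label{eq:F}
F_\epsilon(X):=\frac{|y_2|^2+\delta}{c-x_2}-\frac{|y_1|^2+\delta}{c-x_1}+\epsilon\sum_{j=0}^2G_j(y_j),
\end{equation}
where $\epsilon>0$ is small, and the functions $G_j$ will be chosen later. The first two terms are the inverted ellipsoids; see Note \ref{note:inversion}.

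A point $X\in\S^{n-1}$ is critical for $F_\epsilon-\langle q,\cdot\rangle$ when $DF_\epsilon-q=2\lambda X$ for some $\lambda$. With $u_j:=|y_j|^2$ and $\mu_j:=\lambda-\alpha_j(x)$, this reads
\begin{align}
(-1)^i(u_i+\delta)/\ell_i^2&=p_i+2\lambda x_i, && i=1,2,\label{eq:x}\\
x_1^2+x_2^2+u_0+u_1+u_2&=1,\label{eq:sphere}\\
\epsilon DG_j(y_j)-2\mu_jy_j&=s_j, && j=0,1,2.\label{eq:y}
\end{align}
We call $\zeta:=(x,\lambda,u_0,u_1,u_2)\in\R^6$ the \emph{state} of $X$. Put $\sigma_j:=|s_j|^2/4$. A \emph{limit state} for $q$ is a real solution of \eqref{eq:x}, \eqref{eq:sphere}, and
\begin{equation}\label{eq:limit}
\mu_j^2u_j=\sigma_j,\qquad j=0,1,2,
\end{equation}
with all $u_j\geq0$. If $\epsilon\to0$ and $q$ converges, then the states of critical points remain bounded, and by \eqref{eq:y} they accumulate only at limit states for the limit of $q$. A limit state is \emph{$j$-resonant} if $\mu_j=0$. This forces $s_j=0$, and $\mu_l\neq0$ for $l\neq j$. When $\epsilon=0$, a resonant state with $u_j>0$ corresponds to a whole sphere $|y_j|^2=u_j$ of critical points. The next lemma is the reason for our choice of $F_\epsilon$.

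\begin{lem}\label{lem:resonance}
For every $q$ the following hold.
\begin{enumerate}
\item[(i)] For each $j$ there is at most one $j$-resonant limit state. At such a state, the five equations \eqref{eq:x}, \eqref{eq:sphere}, and $u_l=\sigma_l/\mu_l^2$ for $l\ne j$, together with the equation $\mu_j=0$, have nonzero Jacobian with respect to $\zeta$.
\item[(ii)] There are at most two resonant limit states in all.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{(I)} Four of the six equations in (i) express the other unknowns in terms of $x$:
$$
\lambda=\alpha_j,\qquad u_l=\frac{\sigma_l}{(\alpha_j-\alpha_l)^2},\qquad u_j=1-|x|^2-\sum_{l\neq j}u_l .
$$
After this substitution \eqref{eq:x} becomes $D\Phi_j(x)=p$, where
$$
\Phi_j:=\delta(\alpha_1+\alpha_2)+\alpha_j(1-|x|^2)+\sum_{l\neq j}\frac{\sigma_l}{\alpha_j-\alpha_l}.
$$
Indeed $D\Phi_j=\sum_{l=0}^2(u_l+\delta)D\alpha_l-2\lambda x$. So it suffices to show that on the unit disk $\Phi_j$ has injective gradient and nondegenerate Hessian. This is clear for
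$$
\Phi_0=\frac{\delta}{\ell_2}-\frac{\delta}{\ell_1}+\sigma_1\ell_1-\sigma_2\ell_2 .
$$
Next, since $1+\delta=c^2-\eta$,
$$
\Phi_1=\frac{x_2^2+\eta}{\ell_1}-c-x_1+\frac{\delta}{\ell_2}-\sigma_0\ell_1-\sigma_2\frac{\ell_1\ell_2}{\ell_1+\ell_2}.
$$
The Hessian of the first term has positive trace and determinant $4\eta/\ell_1^4>0$. The other terms are convex, because the harmonic mean is concave. Hence $\Phi_1$ has positive definite Hessian. Finally $\Phi_2(x_1,x_2)=-\Phi_1(x_2,x_1)$, once $\sigma_1$ and $\sigma_2$ are exchanged. So $\Phi_2$ has negative definite Hessian, and (i) follows.

\textbf{(II)} Suppose that all three resonances occur. Then $\sigma_0=\sigma_1=\sigma_2=0$, and $p=:(-a,b)$ is a value of each of $D\Phi_0$, $D\Phi_1$, $D\Phi_2$ on the unit disk. From $\Phi_0$ we get $a=\delta/\ell_1^2$ and $b=\delta/\ell_2^2$ at some point of the disk. One coordinate of that point is at most $1/\sqrt2$, so
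$$
0<\min\{a,b\}\leq \frac{\delta}{(c-1/\sqrt2)^2}<\frac12 .
$$
From $\Phi_1$ we get, at some other point $x$ of the disk,
\begin{equation}\label{eq:ab}
a=1-t^2-\frac{\eta}{\ell_1^2},\qquad b=2t+\frac{\delta}{\ell_2^2},\qquad\text{where}\quad t:=\frac{x_2}{\ell_1}.
\end{equation}
From $\Phi_2$ we get the same relations at a third point, with $a$ and $b$ exchanged. In particular $a,b<1$, and by symmetry we may assume that $a<1/2$. Since $\eta/\ell_1^2\leq1/4$, it follows from \eqref{eq:ab} that $|t|>1/2$. If $t>1/2$, then $b>1$. If $t<-1/2$, then $x_2<0$, so $\ell_2>1$ and $b<-1+\delta<0$. Both cases are impossible.
\end{proof}

It remains to bound, independently of $n$, the contribution which does not come from resonance. The \emph{reduced system} for $q$ consists of \eqref{eq:x}, \eqref{eq:sphere}, and \eqref{eq:limit}, where the $j$-th equation of \eqref{eq:limit} is replaced by $u_j=0$ whenever $s_j=0$. We consider it for $\zeta\in\CC^6$ with $\ell_1\ell_2\neq0$. Let $\mult(\zeta)$ be its multiplicity at $\zeta$, i.e., the dimension of the local algebra, which is zero if $\zeta$ is not a solution. We use two standard properties of an isolated solution of a square holomorphic system \cite[Section 5]{AGV}. Its multiplicity is additive when one equation factors. Further, after a small holomorphic perturbation, the multiplicities of the nearby solutions add up to the original one. We refer to the latter property as \emph{conservation of number}.

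\begin{lem}\label{lem:count}
For $i=1,2$, set $d_i:=5$ if $s_i\ne0$, and $d_i:=3$ if $s_i=0$. Then the reduced system has finitely many solutions, and
$$
\sum_\zeta\mult(\zeta)\leq
\begin{cases}
2d_1d_2,& s_0\neq0,\\
2d_1d_2-8,& s_0=0.
\end{cases}
$$
\end{lem}

\begin{proof}
\textbf{(I)} First we count the solutions with $\lambda\neq0$. There $u_0=\sigma_0/\lambda^2$, and we may use $v_i:=(-1)^i\lambda\ell_i$ as coordinates in place of $x_i$. By \eqref{eq:x},
$$
\lambda^2u_i=W_i:=(-1)^i(p_i+2c\lambda)v_i^2-2v_i^3-\delta\lambda^2 .
$$
Since $\mu_i^2=\lambda^2(v_i-1)^2/v_i^2$, the system becomes $P_1=P_2=Q=0$, where
$$
P_i:=\begin{cases}(v_i-1)^2W_i-\sigma_iv_i^2,& s_i\neq0,\\ W_i,& s_i=0,\end{cases}
$$
and
$$
Q:=\sigma_0-\lambda^2+\sum_{i=1}^2\Big(W_i+\big(c\lambda-(-1)^iv_i\big)^2\Big)
=\sigma_0+\lambda^2\Big(\sum_{i=1}^2(x_i^2+u_i)-1\Big).
$$
As a polynomial in $v_i$, $P_i$ has degree $d_i$ and leading coefficient $-2$. So $\CC[\lambda,v_1,v_2]/(P_1,P_2)$ is a free $\CC[\lambda]$-module of rank $d_1d_2$. The determinant $\Delta(\lambda)$ of multiplication by $Q$ on this module is the product of the values of $Q$ over the $d_1d_2$ pairs of roots of $P_1$ and $P_2$. If $\Delta\not\equiv0$, then its degree is the dimension of $\CC[\lambda,v_1,v_2]/(P_1,P_2,Q)$, which bounds the total multiplicity of the solutions with $\lambda\ne0$.

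To find this degree, let $\lambda\to\infty$ in $\CC$ and follow the roots of $P_i$. When $P_i$ is written as a polynomial in $\ell_i$ and divided by $\lambda^{d_i}$, it converges to $\pm2\ell_i^{d_i-1}(c-\ell_i)$. So $\ell_i$ accumulates only at $c$ and $0$. If $\ell_i\to c$, then $x_i\to0$ and $u_i=\sigma_i/\mu_i^2\to0$. If $\ell_i\to0$, then $x_i\to c$ and $(v_i-1)^2u_i=\sigma_i\ell_i^2\to0$. In that case, along a subsequence, either $u_i\to0$, or else $v_i\to1$ and
$$
u_i+\delta=(-1)^ip_i\ell_i^2+2v_i\ell_ix_i\to0 .
$$
Thus $x_i^2+u_i$ stays bounded and accumulates only at $0$, $c^2$, and $c^2-\delta$. The last two numbers exceed $1$. Hence $Q/\lambda^2$ is bounded, and bounded away from zero, at every pair of roots. So $\deg\Delta=2d_1d_2$. This completes the proof when $s_0\ne0$, since then $\lambda^2u_0=\sigma_0$ forces $\lambda\ne0$.

\textbf{(II)} Now let $s_0=0$, and replace the equation $u_0=0$ by $\lambda^2u_0=0$. The new system has finitely many solutions with $\lambda\neq0$, by part (I). Its solutions with $\lambda=0$ are determined by
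$$
\big((-1)^ip_i-\sigma_i\big)\ell_i^2=\delta,\qquad i=1,2.
$$
There are four of them if $(-1)^ip_i\neq\sigma_i$ for both $i$, and none otherwise. So all solutions are isolated. Perturbing $\sigma_0$, we see by conservation of number that their total multiplicity is at most $2d_1d_2$. When the four solutions exist, the factor $\lambda^2$ accounts for at least $8$ of this total, which leaves at most $2d_1d_2-8$ for the reduced system. The remaining values of $p$ follow by perturbing $p$ and using conservation of number again.
\end{proof}

Let us record one consequence of these lemmas. Near a $j$-resonant limit state $\zeta$, the five equations in Lemma \ref{lem:resonance}(i) define an analytic curve on which $\mu:=\mu_j$ is a coordinate. Write $u_j=U_0(\mu)$ on this curve. The remaining equation of the reduced system is $u_j=0$, so
\begin{equation}\label{eq:order}
\text{$U_0$ vanishes at $\mu=0$ to order exactly $\mult(\zeta)\leq 50$.}
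\end{equation}
Here order $0$ means that $U_0(0)\neq0$.

\begin{note}\label{note:inversion}
Let $\iota$ be the inversion which preserves $\S^{n-1}$ and is centered at the point $c+\sqrt{c^2-1}$ of the $x_i$-axis. Its conformal factor on $\S^{n-1}$ is $\kappa=\sqrt{c^2-1}/\ell_i$, so it magnifies a neighborhood of the point $x_i=1$. We have $y_i\circ\iota=\kappa y_i$ and $\ell_i\circ\iota=\kappa\sqrt{c^2-1}$. Hence
$$
\frac{|y_i|^2+\delta}{\ell_i}=\frac{E\circ\iota}{\kappa},\qquad\text{where}\quad E:=\frac{1}{\sqrt{c^2-1}}\Big(|y_i|^2+\frac{\delta\,\ell_i^2}{c^2-1}\Big).
$$
Thus, up to sign, each of the first two terms of \eqref{eq:F} is the normal velocity at $t=0$ of the image of the ellipsoid $|X|^2=1+2tE(X)$ under an inversion.
\end{note}

\section{Quadratic Perturbations:\\ Proof of Theorem \ref{thm:1}}\label{sec:1}

In this section we take
$$
G_j(y_j):=\sum_{i=1}^{m_j}i\,y_{ji}^2,
$$
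so that $F_\epsilon$ is analytic on $\S^{n-1}$. The next lemma adapts the classical count of the normals of an ellipsoid, in which one solves for the Lagrange multiplier. The parameter $\epsilon$ runs through a sequence.

\begin{lem}\label{lem:split}
Let $\epsilon\to0$, $q\to q^*$, and $\zeta$ be a limit state for $q^*$. Suppose that each function $F_\epsilon-\langle q,\cdot\rangle$ has $L$ distinct critical points on $\S^{n-1}$ whose states converge to $\zeta$. Then $L\leq\mult(\zeta)$ if $\zeta$ is not resonant, and $L\leq \mult(\zeta)+2m_j$ if $\zeta$ is $j$-resonant.
\end{lem}

\begin{proof}
Equation \eqref{eq:y} now reads $2(\epsilon i-\mu_l)y_{li}=s_{li}$. If $\mu_l\neq0$ at $\zeta$, then, for small $\epsilon$, the vector $y_l$ is determined by the state, and
\begin{equation}\label{eq:secular}
u_l=\sum_{i=1}^{m_l}\frac{s_{li}^2}{4(\epsilon i-\mu_l)^2}.
\end{equation}
The right hand side converges to $\sigma_l^*/\mu_l^2$ uniformly on a complex neighborhood of $\zeta$. So, if $\zeta$ is not resonant, the $L$ states are distinct solutions of a holomorphic system which converges to one equivalent to the reduced system. Conservation of number then gives $L\le\mult(\zeta)$.

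Suppose that $\zeta$ is $j$-resonant, and set $\mu:=\mu_j$. By Lemma \ref{lem:resonance}(i) and the implicit function theorem, equations \eqref{eq:x}, \eqref{eq:sphere}, and \eqref{eq:secular} for $l\ne j$ determine the state near $\zeta$ as a holomorphic function of $\mu$ on a fixed disk about $0$. In particular $u_j=U(\mu)$, where $U\to U_0$ uniformly. Each of our critical points is determined by $\mu$ and $y_j$. Consider the holomorphic function
$$
\Psi(\mu):=\Big(U(\mu)-\sum_{i=1}^{m_j}\frac{s_{ji}^2}{4(\epsilon i-\mu)^2}\Big)\prod_{i=1}^{m_j}(\epsilon i-\mu)^2 .
$$
If the value of $\mu$ at a critical point is none of the numbers $\epsilon i$, then $y_j$ is determined by $\mu$, and $\Psi(\mu)=0$. If $\mu=\epsilon i$, then $s_{ji}=0$, so $\Psi$ has at least a double zero there, while $y_j$ is determined up to the sign of $y_{ji}$. Hence $\Psi$ has at least $L$ zeros which tend to $0$, counted with multiplicity. But $s_j\to0$, so $\Psi\to\mu^{2m_j}U_0$ uniformly. By \eqref{eq:order} and Rouch\'e's theorem, $L\leq 2m_j+\mult(\zeta)$.
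\end{proof}

We need one more observation, which holds for any choice of $\C^2$ functions $G_j$. Since $F_\epsilon$ is bounded in $\C^2(\S^{n-1})$ for $\epsilon\leq1$, the function $(F_\epsilon-\langle q,\cdot\rangle)/|q|$ is $\C^2$-close to a height function when $|q|$ is large. So there is a constant $\Lambda$, independent of $\epsilon\leq 1$, such that for $|q|>\Lambda$
\begin{equation}\label{eq:far}
F_\epsilon-\langle q,\cdot\rangle\ \text{has exactly two critical points, both nondegenerate.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Write $n=n_0+n_1+n_2$ with each $n_j\geq\lfloor n/3\rfloor\geq10$, and set
$$
m_0:=n_0-2,\qquad m_1:=n_1,\qquad m_2:=n_2,\qquad \beta:=2\lceil 2n/3\rceil+18.
$$
Then $\beta=2n-2\lfloor n/3\rfloor+18<2n$. By Lemma \ref{lem:parallel} it suffices to show that, for all small $\epsilon>0$ and all $q$, the function $F_\epsilon-\langle q,\cdot\rangle$ has at most $\beta$ critical points.

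Suppose not. Then along some sequence $\epsilon\to0$ we may choose $q$ together with $\beta+1$ distinct critical points. By \eqref{eq:far} we may assume, after passing to a subsequence, that $q\to q^*$ and that each of the $\beta+1$ states converges to a limit state for $q^*$. Let $J$ be the set of those $j$ for which $q^*$ has a $j$-resonant limit state. By Lemmas \ref{lem:resonance}(i) and \ref{lem:split},
$$
\beta+1\leq\sum_\zeta\mult(\zeta)+2\sum_{j\in J}m_j .
$$
By Lemma \ref{lem:resonance}(ii), $J$ has at most two elements. Further $s_j^*=0$ for $j\in J$. So Lemma \ref{lem:count} bounds the right hand side as follows, where $i$ stands for $1$ or $2$:
$$
\begin{array}{c|c|c}
J&\sum\mult(\zeta)\leq&\text{right hand side}\leq\\ \hline
\emptyset&50&50\\
\{0\}&42&38+2n_0\\
\{i\}&30&30+2n_i\\
\{0,i\}&22&18+2n_0+2n_i\\
\{1,2\}&18&18+2n_1+2n_2
\end{array}
$$
Since all $n_j\geq10$, each entry of the last column is at most $18+2(n_j+n_l)$ for some $j\neq l$. This is at most $18+2(n-\lfloor n/3\rfloor)=\beta$, which is a contradiction.
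\end{proof}

\section{Iterating the Construction:\\ Proof of Theorem \ref{thm:2}}\label{sec:2}

The quadratic forms used above break each critical sphere into as many points as an ellipsoid has normals. We now use our own examples in their place. The radius of a critical sphere shifts slightly as it breaks up, so the induction requires a count which tolerates a small variable rescaling of the linear term.

We may assume that $k\geq101$. Let us say that a $\C^{k+1}$ function $g\colon\S^{m-1}\to\R$ is \emph{$\beta$-sparse} if the following holds. For every bounded sequence $s^i\in\R^m$, and every sequence of $\C^k$ functions $T^i\colon\R^2\to\R$ which converges to $1$ in $\C^k$ on compact sets, the equation
$$
\nabla g(\omega)=T^i\big(g(\omega),\langle s^i,\omega\rangle\big)\,(s^i)^\top
$$
has at most $\beta$ solutions $\omega\in\S^{m-1}$ for all large $i$. Taking constant sequences, we see that every linear perturbation of such a function has at most $\beta$ critical points. Every function on $\S^0$ is $2$-sparse. We begin with two known facts about real zeros, whose short proofs we include.

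\begin{lem}\label{lem:real}
Let $H$ be a real analytic map from a neighborhood of $0$ in $\R^d$ to $\R^d$, with a zero of finite multiplicity $N$ at $0$. Suppose that $H^i\to H$ in $\C^N$, and that $H^i$ has $L$ distinct zeros which tend to $0$. Then $L\leq N$.
\end{lem}

\begin{proof}
Otherwise let $z_0,\dots,z_N$ be such zeros. The Kergin interpolant of $H^i$ at these points \cite{kergin,micchelli} is the polynomial map
$$
z\longmapsto\sum_{l=0}^N\int D^lH^i(t_0z_0+\dots+t_lz_l)\,(z-z_0,\dots,z-z_{l-1})\,dt,
$$
where the $l$-th integral is over the standard $l$-simplex, with total mass $1/l!$. It agrees with $H^i$, and therefore vanishes, at $z_0,\dots,z_N$. Its coefficients converge to those of the Taylor polynomial of $H$ of degree $N$. The ideal generated by the components of $H$ in the local ring at $0$ contains the $N$-th power of the maximal ideal. So, by Nakayama's lemma, this Taylor polynomial generates the same ideal, and has multiplicity $N$. This contradicts conservation of number.
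\end{proof}

\begin{lem}\label{lem:rolle}
Let $b_0,\dots,b_l$ be distinct real numbers, $c_0,\dots,c_l$ be real numbers which are not all zero, and $I$ be an interval. If the functions $\phi_i$ are sufficiently small in $\C^l(I)$, depending only on the $b_i$, then $\sum_i c_ie^{b_iw}(1+\phi_i(w))$ has at most $l$ zeros in $I$.
\end{lem}

\begin{proof}
We follow the usual proof of Descartes' rule. We may assume that all $c_i\neq0$. The case $l=0$ is clear. For $l>0$, divide by $e^{b_0w}(1+\phi_0)$ and differentiate. The result is a sum of the same kind with one term fewer, whose error terms are small in $\C^{l-1}(I)$. Now apply induction and Rolle's theorem.
\end{proof}

In the next lemma some $m_j$ may be zero, in which case $G_j$ is omitted and $u_j=\sigma_j=0$. Set $K:=k+2$.

\begin{lem}\label{lem:step}
Let $\beta\geq0$. For each $j$ with $m_j\geq1$, let $g_j$ be a $\beta$-sparse function on $\S^{m_j-1}$, and set $G_j(y):=|y|^Kg_j(y/|y|)$, $G_j(0):=0$. Then $F_\epsilon$ is $(2\beta+154)$-sparse on $\S^{n-1}$ for all small $\epsilon>0$.
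\end{lem}

\begin{proof}
\textbf{(I)} By homogeneity $G_j$ is $\C^{k+1}$, and hence so is $F_\epsilon$. Suppose that the conclusion fails along a sequence $\epsilon\to0$. For each such $\epsilon$ there are sequences $q^i$ and $T^i$ which violate the definition at every $i$. By \eqref{eq:far} and the stability of nondegenerate zeros, the accumulation points of $q^i$ lie in the ball of radius $\Lambda$. So we may select one pair $(q,T)$ for each $\epsilon$ such that, along a subsequence, $q\to q^*$, $T\to1$ in $\C^k$ on compact sets, and the system
\begin{equation}\label{eq:tau}
\nabla F_\epsilon(X)=\tau q^\top,\qquad \tau=T\big(F_\epsilon(X),\langle q,X\rangle\big)
\end{equation}
has $\lfloor 2\beta\rfloor+155$ distinct solutions. From now on we consider only these chosen solutions, and pass to subsequences freely. They satisfy \eqref{eq:x}--\eqref{eq:y} with $\tau q$ in place of $q$, and $\tau\to1$. So we may assume that their states converge to limit states for $q^*$.

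We claim that the number of solutions whose states tend to a given limit state $\zeta$ is at most $\mult(\zeta)$ if $\zeta$ is not resonant, and at most $\beta+3\mult(\zeta)+2$ if it is. By Lemmas \ref{lem:resonance}(ii) and \ref{lem:count}, the total is then at most $2\beta+3\cdot50+4$, which is the desired contradiction.

\textbf{(II)} If $\mu_l\neq0$ at $\zeta$, then the equation $\epsilon DG_l(y_l)-2\mu_ly_l=\tau s_l$ determines $y_l$ as a function of $(x,\lambda,\tau)$ near the limiting values, and this function converges in $\C^k$ to $-\tau s_l^*/(2\mu_l)$. Suppose that this is so for every $l$ with $m_l\geq1$. Then each solution is determined by its state and by $\tau$. These seven unknowns satisfy \eqref{eq:x}, \eqref{eq:sphere}, the three equations $u_l=|y_l|^2$, and the second equation of \eqref{eq:tau}. This system converges in $\C^k$ to one which is equivalent to the reduced system together with $\tau=1$. So by Lemma \ref{lem:real} there are at most $\mult(\zeta)$ solutions.

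\textbf{(III)} It remains to treat the case where $\zeta$ is $j$-resonant and $m_j\geq1$. We drop the index $j$, and set
$$
N:=\mult(\zeta),\qquad r:=|y|,\qquad A:=\epsilon G(y),\qquad B:=\langle s,y\rangle .
$$
Note that $s$, $\mu$, $A$, and $B$ all tend to $0$. Eliminate the other two vectors $y_l$ as in part (II). Then $y$ enters \eqref{eq:x}, \eqref{eq:sphere}, and the equation for $\tau$ only through $r^2$, $A$, and $B$. By Lemma \ref{lem:resonance}(i) and the implicit function theorem, these equations determine the state and $\tau$ as functions of $(\mu,A,B)$ on a fixed neighborhood of $0$. In particular
\begin{equation}\label{eq:UV}
r^2=U(\mu,A,B),\qquad \tau=V(\mu,A,B),
\end{equation}
where $U\to U_0(\mu)$ and $V\to1$ in $\C^k$. Each solution is determined by $\mu$ and $y$.

If $y=0$, then $U(\mu,0,0)=0$. By \eqref{eq:order} and Rolle's theorem there are at most $N$ such solutions. For the others write $y=r\omega$. The tangential and radial parts of the equation for $y$ are
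\begin{equation}\label{eq:polar}
\epsilon r^{K-1}\nabla g(\omega)=\tau s^\top,\qquad 2\mu r=\epsilon Kr^{K-1}g(\omega)-\tau\langle s,\omega\rangle .
\end{equation}
We may assume that, for each solution, the ratio $\theta:=|s|/(\epsilon r^{K-1})$ either stays bounded or tends to infinity. To prove the claim we show that there are at most $\beta$ solutions of the first kind, and at most $2N+2$ of the second.

\textbf{(III.1)} Suppose that $\theta$ is bounded. Then $\mu=O(\epsilon r^{K-2})$ by \eqref{eq:polar}, and $A,B=O(\epsilon r^K)$. So \eqref{eq:UV} gives $U(0,0,0)=r^2(1+O(\epsilon))$. Thus $r_0:=\sqrt{U(0,0,0)}$ is positive and bounded, $\rho:=r/r_0\to1$, and $\tilde s:=s/(\epsilon r_0^{K-1})$ is bounded. Note that $r_0$ and $\tilde s$ are the same for all solutions of this kind. With $a:=g(\omega)$ and $b:=\langle\tilde s,\omega\rangle$ we have
$$
\mu=\frac{\epsilon r_0^{K-2}}{2}\Big(K\rho^{K-2}a-\frac{\tau b}{\rho}\Big),\qquad A=\epsilon r_0^K\rho^Ka,\qquad B=\epsilon r_0^K\rho\, b .
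$$
Substitute these expressions in the equations $\rho^2=U/r_0^2$ and $\tau=V$. Since $K\geq4$, the right hand sides converge to $1$ in $\C^k$ as functions of $(\rho,\tau,a,b)$, on compact sets where $\rho>0$. So these equations determine $\rho$ and $\tau$, near $1$, as functions of $(a,b)$ which converge to $1$ in $\C^k$ on any given compact set. In particular each solution is determined by $\omega$, and the first equation of \eqref{eq:polar} becomes
$$
\nabla g(\omega)=\widetilde T\big(g(\omega),\langle\tilde s,\omega\rangle\big)\,\tilde s^\top,\qquad \widetilde T:=\tau\rho^{1-K}.
$$
We extend $\widetilde T$ to $\R^2$ by cutting off $\widetilde T-1$ outside a fixed disk which contains all values of $(a,b)$. Since $g$ is $\beta$-sparse, there are at most $\beta$ solutions of this kind.

\textbf{(III.2)} Suppose that $\theta\to\infty$. Then $s\neq0$, and we set $\hat s:=s/|s|$ and $t:=1/(\tau\theta)\to0$. The first equation of \eqref{eq:polar} reads $t\nabla g(\omega)=\hat s^\top$. For small $t$ it has exactly two solutions $\omega_\pm(t)$, with $\omega_\pm(0)=\pm\hat s$, and these are bounded in $\C^k$ uniformly in $\hat s$. Fix one branch $\omega(t)$. We show that it carries at most $N+1$ solutions.

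The second equation of \eqref{eq:polar} reads $2\mu r=\tau|s|\big(Ktg(\omega)-\langle\hat s,\omega\rangle\big)$. So $\mu$ is nonzero, and its sign is determined by the branch. Set
$$
w:=\log|\mu|,\qquad \hat r:=\frac{|s|}{2|\mu|},\qquad \hat t:=\frac{\epsilon\hat r^{K-1}}{|s|},\qquad \rho:=\frac{r}{\hat r}.
$$
Then the solutions satisfy
\begin{equation}\label{eq:rhotau}
\rho=\tau\,\big|\langle\hat s,\omega\rangle-Ktg(\omega)\big|,\qquad \tau=V(\mu,A,B),
\end{equation}
where $\omega=\omega(t)$, and
\begin{equation}\label{eq:tAB}
t=\frac{\hat t\rho^{K-1}}{\tau},\qquad A=2|\mu|\hat r^2\rho\,\tau t\,g(\omega),\qquad B=2|\mu|\hat r^2\rho\,\langle\hat s,\omega\rangle .
\end{equation}
In particular, at each solution, $\rho\to1$, $\hat t\to0$, and $\hat r$ is bounded.

Let $I$ be the smallest interval which contains the values of $w$ at the solutions on our branch. Each of $\mu$, $\hat r$, and $\hat t$ is a constant multiple of a fixed power of $e^w$, so its absolute value on $I$ is largest at an endpoint. Hence $\mu$ and $\hat t$ tend to $0$ in $\C^k(I)$, and $\hat r$ is bounded in $\C^k(I)$. After we substitute \eqref{eq:tAB}, the right hand sides of \eqref{eq:rhotau} therefore converge in $\C^k$ to $\tau$ and $1$, uniformly for $w\in I$ and $(\rho,\tau)$ near $(1,1)$. So \eqref{eq:rhotau} determines $\rho$ and $\tau$ as functions of $w$, which tend to $1$ in $\C^k(I)$. Thus each solution is determined by $w$.

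The one equation left is $\rho^2\hat r^2=U(\mu,A,B)$. By \eqref{eq:tAB}, $A/\hat r^2$ and $B/\hat r^2$ tend to $0$ in $\C^k(I)$. So, by Taylor's formula with integral remainder,
$$
\frac{U(\mu,A,B)-U(\mu,0,0)}{\hat r^2}\to0\quad\text{in }\C^{k-1}(I).
$$
By the same formula and \eqref{eq:order}, $U(\mu,0,0)$ is a polynomial of degree less than $N$ plus $\mu^Nh(\mu)$, where $h$ is bounded in $\C^{k-N}$ and $h(0)$ is bounded away from zero. As a function of $w$, the quotient $h(\mu)/h(0)$ tends to $1$ in $\C^{k-N}(I)$. Since $N\leq50$ and $k\geq101$, our equation takes the form
$$
\sum_{i=0}^{N}c_ie^{iw}\big(1+\phi_i(w)\big)-\frac{|s|^2}{4}e^{-2w}\big(1+\phi(w)\big)=0,
$$
where the $c_i$ do not depend on $w$, and $\phi$, $\phi_i\to0$ in $\C^{N+1}(I)$. By Lemma \ref{lem:rolle} it has at most $N+1$ solutions, as desired.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Set $\beta(t):=200\,t^{\log2/\log3}-154$. This function is increasing, and $\beta(n)=2\beta(n/3)+154$. We show by induction that $\S^{n-1}$ carries a $\beta(n)$-sparse function. For $n=1$ this holds because $\beta(1)\geq2$. For $n=2$ it follows from Lemma \ref{lem:step}, with all $m_j=0$ and $\beta=0$, because $\beta(2)>154$. For $n\geq3$ write $n-2=m_0+m_1+m_2$ with all $m_j\leq\lfloor n/3\rfloor$. By induction there is a $\beta(n/3)$-sparse function on $\S^{m_j-1}$ whenever $m_j\geq1$, and Lemma \ref{lem:step} yields a $\beta(n)$-sparse function on $\S^{n-1}$. Lemma \ref{lem:parallel} now provides the hypersurface $M$.
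\end{proof}

\begin{note}
The functions $|y|^Kg(y/|y|)$ are in general only finitely differentiable at the origin, which is why Theorem \ref{thm:2} is stated for finite $k$. We do not know whether a sublinear bound can be attained by analytic hypersurfaces. Nor do we know whether the least value of $\nu(M)$ in $\R^n$ tends to infinity with $n$.
\end{note}

\section{An Explicit Example}\label{sec:ex}

\subsection{}
The first case of Theorem \ref{thm:1} lies in $\R^{30}=\R^2\times\R^8\times\R^{10}\times\R^{10}$. Denoting the coordinates by $(x,w,y,z)$, its support function on $\S^{29}$ is
$$
R+\frac{|z|^2+0.0403}{1.02-x_2}-\frac{|y|^2+0.0403}{1.02-x_1}+\epsilon\Big(\sum_{i=1}^8i\,w_i^2+\sum_{i=1}^{10}i\,(y_i^2+z_i^2)\Big),
$$
where $R$ is sufficiently large and $\epsilon>0$ is sufficiently small. No point of $\R^{30}$ lies on more than $58$ normals of this body, whereas the conjecture asks for $60$.

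\subsection{}
For the hypersurfaces of Section \ref{sec:1}, the estimate in Theorem \ref{thm:1} is correct up to an additive constant. Indeed, when all $s_j=0$, the functions $\Phi_1$ and $\Phi_2$ from the proof of Lemma \ref{lem:resonance} agree on the unit circle. So their difference has an extremum in the open disk, where their gradients take a common value $p$. Since their Hessians are nondegenerate, the gradient of $\Phi_j+\epsilon i(1-|x|^2)$ still takes the value $p$ in the open disk, for $j=1,2$, $1\leq i\leq m_j$, and small $\epsilon$. Each such point $x$ gives two solutions of \eqref{eq:x}--\eqref{eq:y}, in which $y_{ji}=\pm\sqrt{1-|x|^2}$ and all the other coordinates of $y_0$, $y_1$, $y_2$ vanish. Hence at least $2(m_1+m_2)\geq4\lfloor n/3\rfloor$ normals pass through $(p,0,0,0)$.

\end{document}
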